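\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
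\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\medskip\noindent\textsc{Step #1:} \emph{#2}}

\title[Abelian points of bounded height]
{Abelian points of bounded height on varieties\\ with ample cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety with ample cotangent bundle over a
number field $K$. We prove that $X$ has only finitely many points of bounded
height over the maximal abelian extension of $K$. Neither the degree nor the
ramification of the points is restricted, and $X$ may be simply connected.
The proof compares a point with its Galois conjugates. At each prime of
degree one, either Frobenius or inertia gives a congruence between two
conjugates. Ampleness prevents a moving curve from satisfying this
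congruence identically, and the arithmetic Hodge index theorem converts the
failure into a contribution of order $(\log p)/p$ to the height. These
contributions have a divergent sum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{Background}

A set of algebraic points has the \emph{Northcott property} if its subsets
of bounded height are finite. Bombieri and Zannier~\cite{BZ} established
this property for abelian extensions of bounded exponent of a number field,
and for Galois extensions in which enough primes split; see~\cite{Ka} for
recent work. The maximal abelian extension $\Kab$ of a number field $K$
does not have it, since it contains all roots of unity.

One can still ask for which projective varieties $X$ the set $X(\Kab)$ has
the Northcott property. After a finite extension of $K$, any rational curve
on $X$ produces infinitely many abelian points of bounded height, and so
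does any elliptic curve with complex multiplication. In the spirit of Lang's
conjectures~\cite{La}, one expects finiteness when $X$ is hyperbolic.

The height estimates over $\Kab$ in the literature concern \emph{small}
points. Amoroso and Dvornicich~\cite{AD} for $K=\Q$, and Amoroso and
Zannier~\cite{AZ} in general, showed that the positive heights of elements
of $\Kab$ are bounded away from zero. Baker and Silverman~\cite{BS} proved
the analogue for abelian varieties, and Ferraguti and Pagano~\cite{FP}
treat dynamical canonical heights. Such theorems give a fixed positive lower
bound, whereas the Northcott property requires the height to tend to
infinity.

We answer the question for varieties with ample cotangent bundle, the basic
class of hyperbolic varieties in higher dimension. Their rational points
were studied by Noguchi~\cite{No} over function fields, and by
Moriwaki~\cite{Mo1} over number fields when the bundle is also globally
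generated. The recently announced proofs of Vojta's conjecture (see the
account in~\cite{Vo}) concern points of bounded degree, and we do not use
them.

\subsection{Results}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety over a number field $K$, and suppose
that $\Omega^1_{X/K}$ is ample. Let $h$ be a height attached to an ample
line bundle. Then for every $B$ the set
\[
\{P\in X(\Kab):h(P)\le B\}
\]
is finite.
\end{theorem}

The theorem applies to smooth compact ball quotients, among them the fake
projective planes. By~\cite{BD,Xi}, it applies to general complete
intersections of large degrees whose codimension is at least their
dimension. In dimension two or more these are simply connected, so they
have no nonconstant map to an abelian variety.

One cannot replace $\Kab$ by the maximal metabelian extension. Indeed, the
points of the curve $x^4+y^4=1$ for which $x$ is a root of unity have
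bounded height and are abelian over $\Q^{\mathrm{ab}}$.

\begin{corollary}\label{cor:dyn}
Let $X$ be as in Theorem~\ref{thm:main}, let $f:X\to\PP^e$ be a finite
morphism, and let $\Phi$ be an endomorphism of $\PP^e$ of degree at least
two, both defined over $\ov K$. Then $f(P)$ is preperiodic under $\Phi$ for
only finitely many $P\in X(\Kab)$.
\end{corollary}

\begin{proof}[Deduction from the theorem]
Preperiodic points have bounded height, and $f^*\cO(1)$ is ample.
\end{proof}

\subsection{Outline of the proof}

Suppose that there are infinitely many abelian points $P$ of height at most
$B$. We show that $\sum(\log p)/p$ converges, the sum being over the primes
of $K$ of degree one. This is false.

\medskip\noindent\emph{The congruences.}
If $\fp$ is unramified in $K(P)$, its Frobenius element satisfies
$\sigma_\fp P\equiv F(P)\bmod\fp$, where $F$ is the $p$-th power map. If
$\fp$ is ramified, then some $\tau_\fp\ne1$ satisfies
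$\tau_\fp P\equiv P\bmod p^{1/(p-1)}$. The Galois group is abelian, so these
congruences hold at all places above $\fp$. This alternative is the one
used in~\cite{AD,AZ}.

\medskip\noindent\emph{The weights.}
We treat finitely many conjugates of $P$ as the coordinates of one point on
a power of $X$. The coordinate $P$ has weight $1$ and $\sigma_\fp P$ has
weight $1/p$. Each prime then costs $B/p$ and contributes a multiple of
$(\log p)/p$. Taking Frobenius conjugates as extra variables of small
degree, so that many primes enter one inequality, is the technique applied
to interpolation determinants in~\cite{OAI}; see also~\cite{Ba}.

\medskip\noindent\emph{The height inequality.}
We have no control of the Zariski closure of these points, or even of its
dimension. Ikoma's duality theorem~\cite{Ik} allows us to test a height
inequality on classes of curves, an idea that also underlies~\cite{Sz}.
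The Hodge index theorem then gives Proposition~\ref{prop:height}, whose
constants do not depend on the closure.

\medskip\noindent\emph{The barriers.}
That proposition requires a congruence to fail on a fixed proportion of the
special fibre of every test curve. For inertia, this follows from the
ampleness of the conormal bundle of the diagonal. For Frobenius we use the
first arithmetic jet space. Buium~\cite{Bu}, using Raynaud's observation
that Frobenius does not lift~\cite{Ra}, showed that its special fibre is
affine for curves of genus at least two. Proposition~\ref{prop:jet} is a
generic substitute that holds over every subvariety of $X$ and is uniform
in $p$.

\subsection{Conventions}

Fix an embedding $X\subset\PP^e_K$, and let $\cX$ be the closure of $X$
over $\cO_K$. Put $n=\dim X$, $\Omega=\Omega^1_{X/K}$ and $H=\cO(1)$, and
let $\ov H$ carry the Fubini--Study metric. Pullbacks and reductions of a
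sheaf or divisor keep its name. Line bundles are written additively in
intersection products. We write $S^j$ for symmetric powers and $\PP(\cE)$
for the space of rank one quotients of $\cE$.

The symbol $\fp$ is reserved for primes of $K$ with $K_\fp=\Q_p$. By the
prime ideal theorem,
\begin{equation}\label{eq:diverge}
\sum_\fp\frac{\log p}{p}=\infty.
\end{equation}
An \emph{embedding at $\fp$} of a finite extension of $K$ is an embedding
in $\ov\Q_p$ extending $K\subset K_\fp$. The valuation $v$ on $\ov\Q_p$
satisfies $v(p)=1$.

An \emph{arithmetic variety} $\cV$ is a normal integral scheme, projective
and flat over $\cO_K$. A \emph{modification} is a birational morphism of
arithmetic varieties. For a Hermitian line bundle $\ov N$ and an algebraic
point $z$, put
\[
h_{\ov N}(z)=\widehat{\deg}\bigl(\ov N|\,\ov{\{z\}}\bigr)\big/[K(z):K].
\]
It suffices to prove the theorem for $h=h_{\ov H}$ and $B\ge1$.

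We regard the fibre $\cV_\fp$ as a Cartier divisor. If $0\le D\le\cV_\fp$
is Cartier, we give $\cO(D)$ the trivial metric. Then
$h_D(z)=\varphi_D(z)\log p$, where $\varphi_D(z)\in[0,1]$ is the valuation
at $z$ of a local equation of $D$, averaged over the embeddings of $K(z)$
at $\fp$. A sequence of points is \emph{generic} if each proper closed
subset contains only finitely many terms.

\subsection{The varieties attached to a sequence of points}
\label{sec:setup}

Assume from now on that $P_1,P_2,\ldots$ are distinct points of $X(\Kab)$
with $h(P_\nu)\le B$, and put $K_\nu=K(P_\nu)$. Choose a minimal closed
subset of $X$ containing infinitely many of them. It is irreducible of
dimension $k\ge1$, and a subsequence is generic in it. Let $Y$ be its
normalization and $\cY$ the normalization of its closure in $\cX$. We
regard $(P_\nu)$ as a generic sequence on $Y$, which need not be
geometrically irreducible.

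By a diagonal argument we may assume that each $\fp$ is either ramified in
$K_\nu$ for all large $\nu$, or unramified in $K_\nu$ for all large $\nu$.
We call $\fp$ \emph{ramified} or \emph{unramified} accordingly. These
properties persist on passing to a subsequence.

Fix $r\ge1$ such that $S^r\Omega\otimes H^{-1}$ is globally generated. For
all large $\fp$, this remains true on the fibre $X_\fp$, which is smooth.
Moreover, $Y_\fp$ is geometrically normal of pure dimension $k$, and each
of its components is birational to its image in $X_\fp$.

Given a finite set $I$ and conjugates $P_{\nu,i}$ $(i\in I)$ of each
$P_\nu$ over $K$, a subsequence of
\[
z_\nu=(P_{\nu,i})_{i\in I}
\]
is generic in an integral subvariety of $Y^I$. A \emph{variety of
conjugates} is the normalization of the closure of this subvariety in
$\cY^I$, or any modification of it. All but finitely many $z_\nu$ lift to
it, with the same fields of definition. We write $x_i$ for its projections
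to $\cY$ and put $\ov H_i=x_i^*\ov H$. Each $x_i$ is dominant, and
$h_{\ov H_i}(z_\nu)\le B$.

\subsection{Dependency diagram}

An arrow leads from a statement to one whose proof uses it.
\[
\begin{tikzcd}[column sep=small,row sep=small]
& \text{Lemmas \ref{lem:hodge}, \ref{lem:dual}}\arrow[d]
& \text{Lemmas \ref{lem:coh}, \ref{lem:poles}}\arrow[d]\\
& \text{Proposition \ref{prop:height}}\arrow[ddl]\arrow[ddr]
& \text{Proposition \ref{prop:jet}}\arrow[d]\\
\text{Lemmas \ref{lem:inertia}, \ref{lem:bar1}}\arrow[d] &
& \text{Lemmas \ref{lem:rare}, \ref{lem:bar2}}\arrow[d]\\
\text{Corollary \ref{cor:ram}}\arrow[r] & \text{Theorem \ref{thm:main}}
& \text{Corollary \ref{cor:unram}}\arrow[l]
\end{tikzcd}
\]

\section{Arakelov input}\label{sec:input}

Let $\cV$ be an arithmetic variety whose generic fibre has dimension
$d\ge1$. A product of $d$ line bundles without bars denotes the degree on
the generic fibre over $K$. A \emph{test bundle} is an ample Hermitian line
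bundle $\ov A$ on a modification of $\cV$ with smooth generic fibre. We use
three theorems about a smoothly metrized $\Q$-line bundle $\ov N$.

\begin{itemize}
\item[(A)] \emph{Successive minima} \cite[Theorem~1.10]{Zh}. Suppose that
$N$ is ample on the generic fibre and nef on every fibre, and that its
curvature is semipositive. Then every generic sequence satisfies
\[
\liminf h_{\ov N}(z_\nu)\ge\frac{\ov N^{d+1}}{(d+1)N^d}.
\]
\item[(B)] \emph{Hodge index theorem} \cite{Mo2}, \cite[Theorem~1.3]{YZ}.
If $\ov A$ is a test bundle, $\ov N$ is defined on the same modification,
and $N\cdot A^{d-1}=0$, then $\ov N^2\cdot\ov A^{d-1}\le0$.
\item[(C)] \emph{Duality} \cite[Theorem~6.4]{Ik}. If
$\ov N\cdot\ov A^d\ge0$ for every test bundle, then $\ov N$ is
pseudo-effective. That is, $\ov N+\ov L$ is big whenever $\ov L$ is big.
\end{itemize}

We also use the standard facts that a product of nef Hermitian line bundles
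is nonnegative, and that a nef one with positive self-intersection is big.
The bundle $\ov H$ is nef.

\begin{lemma}\label{lem:hodge}
For every test bundle $\ov A$,
\[
\ov N^2\cdot\ov A^{d-1}\le
2\,(N\cdot A^{d-1})\,\frac{\ov N\cdot\ov A^d}{A^d}.
\]
\end{lemma}

\begin{proof}
Apply (B) to $\ov N-\lambda\ov A$ with $\lambda=N\cdot A^{d-1}/A^d$, and
use $\ov A^{d+1}\ge0$.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $\cV$ be a variety of conjugates and $\lambda$ a real number. If
$\ov N\cdot\ov A^d\ge\lambda A^d$ for every test bundle, then
$\liminf h_{\ov N}(z_\nu)\ge\lambda$.
\end{lemma}

\begin{proof}
Let $\mathbf 1$ be the trivial bundle with the constant metric for which
$h_{\mathbf 1}=1$. Then $\mathbf 1\cdot\ov A^d=A^d$, so
$\ov N-\lambda\mathbf 1$ is pseudo-effective by (C). The bundle
$\ov L=\mathbf 1+\sum_i\ov H_i$ is nef, and
$\ov L^{d+1}\ge(d+1)L^d>0$. Hence $\ov N-\lambda\mathbf 1+\eps\ov L$ is big
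for every rational $\eps>0$. A multiple of it has a nonzero section of norm
at most one, so its height is nonnegative outside a proper closed subset.
Since $(z_\nu)$ is generic and $h_{\ov L}(z_\nu)$ is bounded, the lemma
follows as $\eps\to0$.
\end{proof}

\section{The height inequality}\label{sec:height}

Let $\cV$ be a variety of conjugates, and let $\ov A$ be a test bundle on a
modification $\cV'$. For a line bundle $N$ and a $d$-dimensional cycle $Z$
on $\cV'_\fp$, put
\[
\deg N=N\cdot A^{d-1},\qquad \pair NZ=N\cdot A^{d-1}\cdot Z,
\]
where the second degree is taken over $\F_p$. We have $\pair NZ\ge0$ if $Z$
is effective and $N$ is nef on its support. Also,
\begin{equation}\label{eq:pair}
\pair N{\cV'_\fp}=\deg N,\qquad \pair{\cV'_\fp}Z=0,\qquad
\ov N\cdot D\cdot\ov A^{d-1}=\pair ND\log p
\end{equation}
for every Cartier divisor $D$ supported over $\fp$. Since $x_i$ is
nonconstant, $\deg H_i>0$.

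\begin{definition}\label{def:barrier}
Let $c\in(0,1]$ be rational, let $i\ne j$ lie in $I$, let $a,b$ be positive
integers, and put $M=aH_i+bH_j$. A \emph{$c$-barrier} at $\fp$, with
\emph{ends} $(i,j)$ and \emph{type} $(a,b)$, is a Cartier divisor
$0\le D\le\cV_\fp$ such that, for every test bundle,
\[
\pair MD\ge c\deg M\qquad\text{and}\qquad\pair DD\ge-c^{-1}\deg M.
\]
\end{definition}

A barrier remains one on any modification. Thus finitely many barriers can
always be placed on the same $\cV$.

\begin{proposition}[Height inequality]\label{prop:height}
Let $w_i$ $(i\in I)$ be positive rational numbers. Let $\cD$ be a finite
family of $c$-barriers such that two barriers at the same $\fp$ have no end
in common. For $D\in\cD$ with residue characteristic $p_D$, ends $(i,j)$
and type $(a,b)$, put
\[
t_D=\min\{w_i/a,\ w_j/b\},\qquad\varphi_D=\limsup_\nu\varphi_D(z_\nu).
\]
Then
\[
\sum_{D\in\cD}t_D\Bigl(\frac c4-\varphi_D\Bigr)\log p_D
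\le\frac{4B}{c^3}\sum_{i\in I}w_i.
\]
\end{proposition}

\begin{proof}
Put $\eps=c^3/4$ and
\[
\ov N=\sum_iw_i\ov H_i+\eps\sum_Dt_DD.
\]
Fix a test bundle $\ov A$. We split $\ov N$ into pieces in a way that
depends on $\ov A$.

\step1{assigning each barrier to an end.}
For $D\in\cD$, one of the two terms of $M$, say $aH_i$, satisfies
$a\pair{H_i}D\ge\frac c2\deg M$. Assign $D$ to that end, and let $\cD_i$ be
the set of barriers assigned to $i$. Since $\deg M\ge a\deg H_i$ and
$\pair{H_i}D\le\deg H_i$, every $D\in\cD_i$ satisfies
\[
\pair{H_i}D\ge\frac c2\deg H_i,\qquad\deg M\le\frac{2a}c\deg H_i.
\]
As $at_D\le w_i$, the second bound gives
\[
t_D\pair DD\ge-\frac{2w_i}{c^2}\deg H_i.
\]

\step2{the Hodge index theorem.}
Put $\ov N_i=w_i\ov H_i+\eps\sum_{D\in\cD_i}t_DD$. The barriers in $\cD_i$
lie over distinct primes of $K$, so their mutual products vanish. Moreover,
$\ov H_i^2\cdot\ov A^{d-1}\ge0$. By \eqref{eq:pair} and Step~1,
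\begin{align*}
\ov N_i^2\cdot\ov A^{d-1}
&\ge\sum_{D\in\cD_i}
\bigl(2\eps w_it_D\pair{H_i}D+\eps^2t_D^2\pair DD\bigr)\log p_D\\
&\ge w_i\deg H_i\Bigl(\eps c-\frac{2\eps^2}{c^2}\Bigr)
\sum_{D\in\cD_i}t_D\log p_D.
\end{align*}
The factor in parentheses is $\eps c/2$. Since $\deg N_i=w_i\deg H_i>0$,
Lemma~\ref{lem:hodge} gives
\[
\frac{\ov N_i\cdot\ov A^d}{A^d}\ge
\frac{\eps c}4\sum_{D\in\cD_i}t_D\log p_D.
\]

\step3{duality.}
Summing over $i$, we obtain $\ov N\cdot\ov A^d\ge\lambda A^d$ with
$\lambda=\frac{\eps c}4\sum_{D\in\cD}t_D\log p_D$. Neither $\ov N$ nor
$\lambda$ depends on $\ov A$. By Lemma~\ref{lem:dual},
\[
\lambda\le\liminf h_{\ov N}(z_\nu)
\le B\sum_iw_i+\eps\sum_Dt_D\varphi_D\log p_D.
\]
Dividing by $\eps$ proves the proposition.
\end{proof}

\section{The jet proposition}\label{sec:jet}

Let $\fp$ be large, and let $F$ denote the absolute Frobenius in
characteristic $p$. Let $\cJ$ be the ideal sheaf in $\cX\times_{\cO_K}\cX$
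of the graph of $F:X_\fp\to X_\fp$. In homogeneous coordinates $y,y'$ on the
two factors, it is generated by
\begin{equation}\label{eq:graph}
\fp\qquad\text{and the forms}\qquad y_i^py_j'-y_j^py_i'.
\end{equation}
Through the first projection, $\cE=\cJ/\cJ^2$ is a vector bundle of rank
$n+1$ on $X_\fp$. If $e_0$ is the class of $p$, there is an exact sequence
\begin{equation}\label{eq:ext}
0\longrightarrow\cO\,e_0\longrightarrow\cE\longrightarrow F^*\Omega
\longrightarrow0.
\end{equation}
Hence $S^j\cE$ is filtered by the subbundles $e_0^{j-i}S^i\cE$
$(0\le i\le j)$, with quotients $F^*S^i\Omega$. We call the divisor $e_0=0$
in $\PP(\cE)$ the \emph{boundary}. Its complement is the special fibre of
Buium's first jet space. We pull these bundles back to $Y_\fp$.

\begin{proposition}[Sections on the jet space]\label{prop:jet}
There are integers $m,a\ge1$ with the following property. For every large
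$\fp$ there is a section $s_\fp\in H^0(Y_\fp,H^{ap})$, nonzero on each
component, such that the elements of
\[
U_\fp=H^0\bigl(Y_\fp,\ S^m\cE\otimes H^{-p}\bigr)
\]
have no common zero in $\PP(\cE)$ above the open set $s_\fp\ne0$.
\end{proposition}

The important point is that $m$ and $a$ do not depend on $\fp$. The first
of the two lemmas below follows an argument of Arapura~\cite{Ar}. The
second uses the divided differential of a lift of Frobenius, as
in~\cite{Ra}.

\begin{lemma}[Cohomology of Frobenius pullbacks]\label{lem:coh}
Let $\cG$ be a vector bundle on $Y$.
\begin{itemize}
\item[(a)] We have $h^1(Y_\fp,F^*\cG)=O_{\cG}(p^k)$.
\item[(b)] For each $b\ge1$ there is an integer $j(b)\ge0$ such that, if
$\cG=S^j\Omega\otimes H^{-b}$ with $j>j(b)$, then $F^*\cG$ is globally
generated and $H^1(Y_\fp,F^*\cG)=0$ for all $\fp$ large in terms of $j$ and
$b$.
\end{itemize}
\end{lemma}

\begin{proof}
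Choose a finite linear projection $Y\to\PP^k$, and a finite resolution of
the direct image of $\cO_Y$ by sums of line bundles. It remains exact modulo
every large $\fp$. Therefore, uniformly in $\fp$, we have
$h^i(Y_\fp,H^t)=O((1+|t|)^k)$, and this number is zero if $i>0$ and $t$ is
large.

Take an exact sequence $\cG_{k-1}\to\cdots\to\cG_0\to\cG\to0$ on $Y$, where
$\cG_i$ is a sum of copies of some $H^{a_i}$. It is locally split, so it
remains exact after reduction modulo a large $\fp$ and pullback by $F$. Thus
\[
h^1(Y_\fp,F^*\cG)\le\sum_{i<k}h^{i+1}(Y_\fp,F^*\cG_i).
\]
Since $F^*H^{a_i}=H^{a_ip}$, this proves (a). It also proves (b), provided
that we can take all $a_i\ge1$.

For this, choose $R\ge1$ such that $\cO_Y$ is $R$-regular with respect to
$H$. By Mumford's theorem \cite[Theorem~1.8.5]{Laz}, a $0$-regular sheaf is
globally generated, and the long exact sequence shows that the kernel of
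its evaluation map is $R$-regular. The pullback of $\Omega$ to $Y$ is ample,
so $\cG\otimes H^{-kR}$ is $0$-regular for all large $j$. We may then take
$a_i=(k-i)R$.
\end{proof}

Let $W$ be a connected component of $Y_\fp\otimes\ov\F_p$, with function
field $\kappa$. Let $\delta$ be a closed point of the generic fibre of
$\PP(\cE)\to W$, not on the boundary, whose residue field is separable over
$\kappa$. Let $W'$ be the normalization of $W$ in a Galois closure of that
field. We view $\delta$ as a rational linear form on $\cE$ over $W'$, scaled
so that $\delta(e_0)=1$. Outside a set of codimension two it is a surjection
\[
\delta:\cE\longrightarrow\cO_{W'}(Z)
\]
for an effective Weil divisor $Z$. For any divisor $T$ on $W'$, put
$\mu(T)=T\cdot H^{k-1}/H^k$, so that $\mu(H)=1$.

\begin{lemma}[A lift of Frobenius has many poles]\label{lem:poles}
If $\fp$ is large, then $\mu(Z)\ge p/(3r)$ for all such $W$ and $\delta$.
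\end{lemma}

\begin{proof}
Suppose that $F^*\Omega\to\cO(T)$ is a nonzero map defined outside a set of
codimension two in $W'$. Its $r$-th symmetric power gives a nonzero map
from the globally generated bundle $F^*(S^r\Omega\otimes H^{-1})$ to
$\cO(rT)\otimes H^{-p}$. Hence
\begin{equation}\label{eq:slope}
\mu(T)\ge p/r.
\end{equation}

If $\delta$ is not $\kappa$-rational, it has a conjugate
$\delta'\ne\delta$, with polar divisor $Z'$ and $\mu(Z')=\mu(Z)$. The
difference $\delta-\delta'$ kills $e_0$. By \eqref{eq:ext} it is a nonzero
map $F^*\Omega\to\cO(Z+Z')$, and \eqref{eq:slope} gives $2\mu(Z)\ge p/r$.

Now suppose that $\delta$ is $\kappa$-rational, so that $W'=W$. For a local
function $f$ on $\cX$, let $e(f)\in\cE$ be the class of
$1\otimes f-f^p\otimes1$. Then
\begin{align*}
e(f+g)&=e(f)+e(g)-\frac{(f+g)^p-f^p-g^p}{p}\,e_0,\\
e(fg)&=f^pe(g)+g^pe(f).
\end{align*}
It follows that
\[
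\zeta(f)=f^{p-1}df+d\bigl(\delta(e(f))\bigr)\in\Omega^1_{\kappa/\ov\F_p}
\]
is additive and satisfies $\zeta(fg)=f^p\zeta(g)+g^p\zeta(f)$. So $\zeta$
induces a linear map $F^*\Omega\to\Omega^1_W(2Z)$ outside a set of
codimension two.

This map is nonzero. Indeed, the functions $f$ generate $\kappa$ over
$\ov\F_p$, so $df\ne0$ for one of them. The Cartier operator sends
$\zeta(f)$ to $df$.

Fix a generically injective map from $\Omega^1_Y$ to a sum of copies of
$H^{a_0}$. For large $\fp$ it is generically injective on every $W$.
Composing with it gives a nonzero map $F^*\Omega\to H^{a_0}(2Z)$. By
\eqref{eq:slope}, $2\mu(Z)+a_0\ge p/r$, which suffices for large $p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jet}]
We first work on one component $W$ as above.

\step1{the parameters.}
The bundle $S^j\cE\otimes H^{-p}$ is filtered with quotients
$F^*(S^i\Omega\otimes H^{-1})$. By Lemma~\ref{lem:coh}, only those with
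$i\le j(1)$ contribute to $H^1$ when $\fp$ is large. Hence there is a
constant $C_0$, independent of $j$, such that
\begin{equation}\label{eq:h1}
h^1(W,S^j\cE\otimes H^{-p})\le C_0p^k
\end{equation}
for all $\fp$ large in terms of $j$. Choose $b\ge1$ with $b^k>k!\,C_0$, and
put
\[
j_1=j(b+1),\qquad m=j_1+3rb+1.
\]
From now on $\fp$ is large in terms of $m$. In particular, $p>m^n$.

\step2{extending sections from the thickened boundary.}
Put
\[
\cS=S^m\cE\big/e_0^{m-j_1}S^{j_1}\cE,\qquad
\Sigma=H^0\bigl(W,\ \cS\otimes H^{-(b+1)p}\bigr).
\]
The quotients in the filtration of $\cS\otimes H^{-(b+1)p}$ are
$F^*(S^i\Omega\otimes H^{-b-1})$ with $j_1<i\le m$. They are globally
generated and have no $H^1$. So $\Sigma$ maps onto the sections of the top
quotient, and the elements of $\Sigma$ have no common zero on the boundary.

Let $\sigma\in\Sigma$. For $u\in H^0(W,H^{bp})$, the obstruction to lifting
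$u\sigma$ to a section of $S^m\cE\otimes H^{-p}$ lies in
$H^1(W,S^{j_1}\cE\otimes H^{-p})$ and is linear in $u$. Since $W$ is finite
over $\PP^k$,
\[
h^0(W,H^{bp})\ge(bp)^k/k!>C_0p^k.
\]
By \eqref{eq:h1}, there are therefore $u\ne0$ and
$g\in H^0(W,S^m\cE\otimes H^{-p})$ with
\begin{equation}\label{eq:lift}
g\equiv u\sigma\pmod{e_0^{m-j_1}}.
\end{equation}

\step3{there is no common zero on the generic fibre.}
Consider the common zeros of $H^0(W,S^m\cE\otimes H^{-p})$ on the generic
fibre $\PP^n_\kappa$. By Step~2 they avoid the boundary, which is a
hyperplane. So they are finite in number. Suppose that $\delta$ is one of
them. By B\'ezout's theorem its degree over $\kappa$ is at most $m^n<p$.
Hence it is separable, and Lemma~\ref{lem:poles} applies to its polar
divisor $Z$.

Let $T$ be a component of $Z$, with multiplicity $\ell$. At the generic
point of $T$, the quotient $\cE\to\cO(Z)$ defines a point of the boundary.
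Since $\ov\F_p$ is infinite, we can choose $\sigma\in\Sigma$ that vanishes
at none of these finitely many points. Take $u$ and $g$ as in
\eqref{eq:lift}. Near the generic point of $T$, trivialize $H$ and write
\[
g=u\tilde\sigma+e_0^{m-j_1}g',
\]
where $\tilde\sigma$ is a local lift of $\sigma$ and $g'$ is a local section
of $S^{j_1}\cE$. Evaluating at $\delta$ gives
$u\,\tilde\sigma(\delta)=-g'(\delta)$. Along $T$, the function
$\tilde\sigma(\delta)$ has a pole of order exactly $m\ell$, while
$g'(\delta)$ has a pole of order at most $j_1\ell$. Therefore
$\operatorname{div}u\ge(m-j_1)Z$ on $W'$, and
\[
bp=\mu(\operatorname{div}u)\ge(3rb+1)\frac p{3r}>bp.
\]
This is impossible.

\step4{the resultant.}
The components $W$ are disjoint. By Step~3, general elements
$g_0,\ldots,g_n$ of $U_\fp\otimes\ov\F_p$ have no common zero on the generic
fibre over any of them. Since $\det\cE=(\det\Omega)^p$, their fibrewise
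resultant is a section of $\cR^p$, where
\[
\cR=(\det\Omega)^{m^{n+1}}\otimes H^{-(n+1)m^n}
\]
does not depend on $\fp$. This section is nonzero on every $W$, and it
vanishes on the image of the common zero set of $U_\fp$. That image is
defined over $\F_p$, so the sections of $\cR^p$ vanishing on it are spanned
by sections defined over $\F_p$. Choose one of the latter that is nonzero on
each component of $Y_\fp$. Finally, fix $a\ge1$ and a nonzero section of
$H^a\otimes\cR^{-1}$ on $Y$. Multiplying by its $p$-th power gives $s_\fp$.
\end{proof}

\section{The ramified primes}\label{sec:ram}

The following congruence is standard; compare~\cite{AZ}.

\begin{lemma}[Inertia congruence]\label{lem:inertia}
Let $L/K$ be a finite abelian extension ramified at $\fp$. There is
$\tau\in\operatorname{Gal}(L/K)$, with $\tau\ne1$ and $\tau^{p(p-1)}=1$,
such that for every embedding at $\fp$,
\[
v(\tau y-y)\ge\frac1{p-1}\qquad(y\in L,\ v(y)\ge0).
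\]
\end{lemma}

\begin{proof}
Fix one embedding, and let $U$ be the maximal unramified extension of
$\Q_p$. By the local Kronecker--Weber theorem, $L\subset U(\xi)$ for a root
of unity $\xi$ of order $p^j$. Take $j$ minimal, so that $j\ge1$. Some
element of $\operatorname{Gal}(U(\xi)/U(\xi^p))$ acts nontrivially on $L$;
let $\tau$ be its restriction. This group has order $p$ or $p-1$. Its
elements multiply $\xi$ by $p$-th roots of unity, and $\xi$ generates the
integers of $U(\xi)$ over those of $U$. This proves the congruence for our
embedding. Every other embedding differs from it by an automorphism of $L$
over $K$, and that automorphism commutes with $\tau$.
\end{proof}

\begin{lemma}[The diagonal barrier]\label{lem:bar1}
Let $\fp$ be large and ramified. Suppose that $P_{\nu,j}=\tau_\nu P_{\nu,i}$
for all large $\nu$, with $\tau_\nu$ as in Lemma~\ref{lem:inertia} for
$L=K_\nu$. Put $c_1=1/(2r+1)$. Then some variety of conjugates carries a
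$c_1$-barrier $D$ at $\fp$, with ends $(i,j)$ and type $(p,p)$, such that
$\varphi_D(z_\nu)=0$ for all large $\nu$.
\end{lemma}

\begin{proof}
Let $\cI$ be the inverse image under $(x_i,x_j)$ of the ideal of the
diagonal of $\cX$. It is nonzero, because $P_{\nu,i}$ generates $K_\nu$ and
$\tau_\nu\ne1$. After a modification we can write
\[
\cI=\cO(-R),\qquad\fp\cO+\cI^p=\cO(-E)
\]
with effective Cartier divisors $R$ and $E$. Put $D=\cV_\fp-E$,
$M_0=H_i+H_j$ and $M=pM_0$. The diagonal is cut out by forms of bidegree
$(1,1)$, so $M_0-R$ and $M-E$ are nef on $\cV_\fp$. By
Lemma~\ref{lem:inertia}, the ideal $\cI^p$ has valuation at least one at
$z_\nu$ for each embedding at $\fp$. Hence $\varphi_D(z_\nu)=0$.

Fix a test bundle on $\cV'$. First,
\[
\pair DD=-\pair ED\ge-\pair MD\ge-\deg M.
\]
Next write $\cV'_\fp=G+D_0$ as a cycle, where $G$ collects the components
that map into the diagonal. The divisor $E$ contains no component of $D_0$,
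so $D\ge D_0$. On a component of $G$ we have $H_i=H_j$, and $\cO(-R)$ is a
quotient of $\Omega$. Thus $-rR-H_i$ is globally generated there. Also,
$\pair RG+\pair R{D_0}=\deg R\ge0$. Therefore
\[
\pair{M_0}G\le-2r\pair RG\le2r\pair R{D_0}\le2r\pair{M_0}{D_0}.
\]
Adding $\pair{M_0}{D_0}$ gives $\deg M_0\le(2r+1)\pair{M_0}D$.
\end{proof}

\begin{corollary}\label{cor:ram}
Every finite set $\cP$ of large ramified primes satisfies
\[
\sum_{\fp\in\cP}\frac{\log p}p\le32\,c_1^{-4}B.
\]
\end{corollary}

\begin{proof}
Let $I=\prod_{\fp\in\cP}\Z/p(p-1)\Z$, with standard generators
$\gamma_\fp$. For large $\nu$, map $I$ to $\operatorname{Gal}(K_\nu/K)$ by
sending $\gamma_\fp$ to the element given by Lemma~\ref{lem:inertia}. Put
$P_{\nu,\gamma}=\gamma P_\nu$ for $\gamma\in I$. Since $\gamma_\fp$ has even
order, $I$ is a disjoint union of $|I|/2$ pairs
$\{\gamma,\gamma+\gamma_\fp\}$. Lemma~\ref{lem:bar1} attaches a barrier at
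$\fp$ to each pair. Apply Proposition~\ref{prop:height} with all weights
equal to one. Then $t_D=1/p$ and $\varphi_D=0$, so
\[
\frac{|I|}2\cdot\frac{c_1}4\sum_{\fp\in\cP}\frac{\log p}p
\le\frac{4B}{c_1^3}\,|I|.\qedhere
\]
\end{proof}

\section{The unramified primes}\label{sec:unram}

Let $m$, $a$ and $s_\fp$ be as in Proposition~\ref{prop:jet}, and let $\cP$
be a finite set of large unramified primes. For $\fp\in\cP$, let
$\eta_{\fp,\nu}$ be the proportion of the embeddings of $K_\nu$ at $\fp$ for
which $s_\fp$ vanishes at the reduction of $P_\nu$. After passing to a
subsequence, we may assume that $\eta_{\fp,\nu}$ tends to a limit
$\eta_\fp$ for each $\fp\in\cP$.

\begin{lemma}[The exceptional divisors are rarely met]\label{lem:rare}
For every rational $\eps\in(0,1/a]$,
\[
\sum_{\fp\in\cP}(\eta_\fp-ka\eps)\frac{\log p}p\le\frac B\eps.
\]
\end{lemma}

\begin{proof}
Blow up $\cY$ along the subschemes $\{s_\fp=0\}\subset Y_\fp$ for
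$\fp\in\cP$. Write the new fibre over $\fp$ as $E_\fp+D_\fp$, where $E_\fp$
is the exceptional divisor. The centre is locally defined by the regular
sequence $(p,s_\fp)$. So $D_\fp\cong Y_\fp$, and the restriction of
$\cO(D_\fp)$ to $D_\fp$ is $H^{-ap}$. For large $\fp$, Serre vanishing shows
that $s_\fp$ lifts to $\cY$. Hence $apH-E_\fp$ is nef on the fibre. Since
$a\eps\le1$, the bundle
\[
\ov N=\ov H+\sum_{\fp\in\cP}\frac\eps p\,D_\fp
\]
is nef on every fibre. We have
\begin{align*}
\ov N^{k+1}
&=\ov H^{k+1}+\sum_{\fp\in\cP}\frac{\eps\log p}p
\sum_{j=0}^k(1-a\eps)^j\,H^k\\
&\ge(k+1)H^k\,(1-ka\eps)\sum_{\fp\in\cP}\frac{\eps\log p}p.
\end{align*}
These numbers are unchanged by normalizing the blowup. As $K_\nu$ is
unramified at $\fp$, we have $\varphi_{D_\fp}(P_\nu)=1-\eta_{\fp,\nu}$.
Theorem (A) of \S\ref{sec:input} now gives
\[
(1-ka\eps)\sum_{\fp\in\cP}\frac{\eps\log p}p
\le B+\sum_{\fp\in\cP}(1-\eta_\fp)\frac{\eps\log p}p,
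\]
which is the assertion.
\end{proof}

Let $I=\{0\}\cup\cP$. Put $P_{\nu,0}=P_\nu$ and
$P_{\nu,\fp}=\sigma_\fp P_\nu$, where $\sigma_\fp$ is the Frobenius element
of $\operatorname{Gal}(K_\nu/K)$ at $\fp$. For every embedding at $\fp$,
\begin{equation}\label{eq:frob}
P_{\nu,\fp}\equiv F(P_{\nu,0})\pmod p.
\end{equation}

\begin{lemma}[The Frobenius barrier]\label{lem:bar2}
Let $\fp\in\cP$, and put $c_2=1/(2m+3)$. Some variety of conjugates carries
a $c_2$-barrier $D$ at $\fp$, with ends $(0,\fp)$ and type $(p,1)$, such
that $\varphi_D(z_\nu)\le\eta_{\fp,\nu}$ for all large $\nu$.
\end{lemma}

\begin{proof}
Put $M=pH_0+H_\fp$.

\step1{construction.}
After a modification, the inverse image of $\cJ$ under $(x_0,x_\fp)$ is
$\cO(-E)$ with $0\le E\le\cV_\fp$. By \eqref{eq:graph}, $M-E$ is nef on
$\cV_\fp$. The scheme $E$ maps into the graph of $F$. Hence $H_\fp=pH_0$ on
$E$, and $\cO(-E)|_E$ is a quotient of $x_0^*\cE$. We thus obtain a map
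\[
U_\fp\otimes H_0^p|_E\longrightarrow\cO(-mE)\big/\cO(-(m+1)E).
\]
Write its image as $\fa/\cO(-(m+1)E)$ for an ideal sheaf $\fa$. On a further
modification, the same construction gives the inverse image ideal of $\fa$.
We may therefore assume that $\fa=\cO(-Q)$, where $Q$ is Cartier and
$mE\le Q\le(m+1)E$. Put
\[
G=(m+1)E-Q,\qquad D=\cV_\fp-G.
\]
Then $0\le G\le E$, and the image above is $\cO(-Q)|_G$. Consequently
\begin{equation}\label{eq:neg}
-Q-pH_0\quad\text{is globally generated on $G$.}
\end{equation}

\step2{the value at $z_\nu$.}
Fix an embedding of $K_\nu$ at $\fp$. By \eqref{eq:frob}, the divisor $E$
has valuation one at $z_\nu$. The reduction of $z_\nu$ lies on $E$, where
the quotient $\cE\to\cO(-E)|_E$ defines a point of $\PP(\cE)$ above the
reduction of $P_\nu$. Suppose that $s_\fp$ does not vanish at the reduction
of $P_\nu$. By Proposition~\ref{prop:jet}, some element of $U_\fp$ is
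nonzero at this point of $\PP(\cE)$. Then $Q=mE$ and $G=E$ near the
reduction of $z_\nu$, so $D$ has valuation zero. At every other embedding
its valuation is at most one. Hence $\varphi_D(z_\nu)\le\eta_{\fp,\nu}$.

\step3{the two inequalities.}
The bundle $(m+1)M-Q=(m+1)(M-E)+G$ is nef on $\cV_\fp$. For a curve
contained in $G$ this follows from \eqref{eq:neg}, and any other curve meets
$G$ nonnegatively.

Fix a test bundle. As $Q$ is vertical, $\pair QG+\pair QD=0$. Since
$M=2pH_0$ on $G$, it follows from \eqref{eq:neg} that
\[
0\le\tfrac12\pair MG\le-\pair QG=\pair QD\le(m+1)\pair MD.
\]
Thus $\deg M=\pair MG+\pair MD\le(2m+3)\pair MD$. Finally,
\[
\pair DD=-\pair GD=\pair QD-(m+1)\pair ED\ge-(m+1)\deg M,
\]
because $\pair QD\ge0$ and $\pair ED\le\pair MD\le\deg M$.
\end{proof}

\begin{corollary}\label{cor:unram}
Put $C=32c_2^{-4}+64ka\,c_2^{-2}$. Every finite set $\cP$ of large
unramified primes satisfies
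\[
\sum_{\fp\in\cP}\frac{\log p}p\le CB\Bigl(1+\sum_{\fp\in\cP}\frac1p\Bigr).
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:height} to the barriers of
Lemma~\ref{lem:bar2}, with $w_0=1$ and $w_\fp=1/p$. There is one barrier at
each $\fp$, and $t_D=1/p$. Hence
\[
\sum_{\fp\in\cP}\Bigl(\frac{c_2}4-\eta_\fp\Bigr)\frac{\log p}p
\le\frac{4B}{c_2^3}\Bigl(1+\sum_{\fp\in\cP}\frac1p\Bigr).
\]
Lemma~\ref{lem:rare} with $\eps=c_2/(8ka)$ gives
\[
\sum_{\fp\in\cP}\Bigl(\eta_\fp-\frac{c_2}8\Bigr)\frac{\log p}p
\le\frac{8kaB}{c_2}.
\]
Add the two inequalities and multiply by $8/c_2$.
\end{proof}

\section{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails, there are a sequence $(P_\nu)$ and a variety $Y$ as in
\S\ref{sec:setup}. The constants $c_1$ and $C$, and the meaning of
``large'', depend only on $K$, $X$ and $Y$. In particular, they are
independent of the sets $\cP$ and of the subsequences chosen in
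\S\S\ref{sec:ram}--\ref{sec:unram}.

By Corollary~\ref{cor:ram}, the sum of $(\log p)/p$ over the ramified primes
converges. Now let $\cP$ be a finite set of large unramified primes, each
with $\log p\ge2CB$. Corollary~\ref{cor:unram} gives
\[
\sum_{\fp\in\cP}\frac{\log p}p\le
CB+\frac12\sum_{\fp\in\cP}\frac{\log p}p,
\]
so this sum is at most $2CB$. Hence the sum over the unramified primes
converges as well. Every $\fp$ is of one of the two kinds, which contradicts
\eqref{eq:diverge}.
\end{proof}

\begin{remark}[Limits of the result]
The proof passes to subsequences and gives no explicit bound for the number
or the degrees of the points. It does not show that $X(\Kab)$ is finite.
Nor does it cover all hyperbolic varieties, or prove that the abelian points
of bounded height on an arbitrary variety of general type fail to be
Zariski dense.
\end{remark}

\begin{remark}[The role of the hypotheses]
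\leavevmode
\begin{enumerate}
\item[(i)] Commutativity of the Galois group makes one conjugate of $P$
serve at all places above $\fp$, both in Lemma~\ref{lem:inertia} and in
\eqref{eq:frob}. It also makes the group $I$ in Corollary~\ref{cor:ram}
finite.
\item[(ii)] Ampleness of $\Omega$ is used in Lemmas~\ref{lem:coh},
\ref{lem:poles} and~\ref{lem:bar1}. The proof of
Proposition~\ref{prop:height} does not use it.
\item[(iii)] The restriction to primes with $K_\fp=\Q_p$ makes both
congruences worth a multiple of $(\log p)/p$, and these primes suffice for
the divergence in \eqref{eq:diverge}.
\end{enumerate}
\end{remark}

\end{document}
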